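\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\sech}{sech}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Failure of decay for semilinear damped waves]{Compactly supported periodic waves and the failure of decay for semilinear damped wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quantified Tauberian theorems show that any non-trivial damping stabilises the linear wave equation on a compact manifold. We prove that this is false for semilinear equations, even for small smooth solutions of the defocusing cubic equation. For every odd real-analytic function $f$ which is not linear we construct smooth metrics such that $\partial_t^2u-\Delta u+f(u)=0$ has arbitrarily small smooth time-periodic solutions supported in a prescribed ball. Thus unique continuation fails, and no damping outside the ball stabilises the equation.
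\end{abstract}

\maketitle

\section{Introduction}

Quantified Tauberian theorems turn resolvent estimates into rates of decay, and their best known application is to damped wave equations; see \cite{CST20} for a survey. The basic result is due to Batty and Duyckaerts \cite{BD08}.

\begin{thm}\label{thm:BD}
Let $A$ generate a bounded $C_0$-semigroup $(T(t))_{t\ge0}$ on a complex Banach space. Assume that $A$ has no spectrum on $i\RR$ and that $\|R(is,A)\|\le M(|s|)$ for $s\in\RR$, where $M$ is continuous and non-decreasing. Put $M_{\log}(s)=M(s)(\log(1+s)+\log(1+M(s)))$. Then there is $c>0$ such that $\|T(t)A^{-1}\|=O(1/M_{\log}^{-1}(ct))$ as $t\to\infty$.
\end{thm}

Much is known about the sharpness of this rate. Borichev and Tomilov \cite{BT10} showed that for polynomial $M$ the logarithmic correction is needed on Banach spaces but not on Hilbert spaces. These two statements were extended to large classes of functions $M$ by Debruyne and Seifert \cite{DS19} and by Rozendaal, Seifert and Stahn \cite{RSS19}, respectively. Here we ask whether the decay itself survives a non-linear perturbation.

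Let $(\MM,g)$ be a compact connected smooth Riemannian manifold of dimension $d$, let $\gamma\ge0$ be smooth and not identically zero, and consider
\begin{equation}\label{eq:damped}
\partial_t^2u-\Delta_gu+\gamma(x)\partial_tu+f(u)=0,
\end{equation}
with Dirichlet conditions if $\MM$ has a boundary. Suppose first that $f(u)=mu$, where $m\ge0$, and $m>0$ if there is no boundary. Then \eqref{eq:damped} defines a contraction semigroup on the energy space, and by Lebeau's resolvent estimate \cite{Leb96} we may take $M(s)=Ce^{Cs}$ in Theorem~\ref{thm:BD}. This gives the theorem of Lebeau and Burq \cite{Bur98,Leb96}.

\begin{cor}\label{cor:Leb}
For every metric $g$ and every damping $\gamma$ as above, the semigroup of the linear equation satisfies $\|T(t)A^{-1}\|=O(1/\log t)$ as $t\to\infty$. In particular, all solutions of finite energy tend to zero.
\end{cor}

Now let $f(u)=mu+u^3$ and $d\le3$. The equation is globally well posed, its energy is coercive and non-increasing, and zero is its only equilibrium. Does every solution still tend to zero? The answer is positive under geometric assumptions on $\gamma$, by work of Zuazua \cite{Zua90} and of Dehman, Lebeau and Zuazua \cite{DLZ03}. Joly and Laurent proved it under the geometric control condition \cite{JL13}, and then in several geometries with trapped rays where $\|T(t)A^{-1}\|$ decays sufficiently fast \cite{JL20}. All these results rest on a unique continuation property: a solution with $\partial_tu=0$ on $\RR\times\{\gamma>0\}$ is stationary. For linear equations with time-independent coefficients this holds for every $\gamma$; see \cite{RZ98,Tat95}. For analytic $f$ it holds under the geometric control condition \cite{JL13,LL24}. To our knowledge, both stabilisation and unique continuation have remained open for general $\gamma$. The closest negative results are local ones. Alinhac and Baouendi \cite{AB95} treat linear equations with complex time-dependent potentials, and M\'etivier \cite{Met93} treats specially constructed analytic non-linear systems. Neither applies to \eqref{eq:damped}, where the potential in the equation for $\partial_tu$ is $f'(u)$ and cannot be chosen.

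We answer both questions in the negative. \emph{Let $f$ be any odd real-analytic function which is not linear, and let $\Omega$ be any ball in a manifold of dimension $d\ge2$. We show that the metric can be changed inside $\Omega$ so that the undamped equation has non-stationary smooth time-periodic solutions which are supported in $\Omega$ and arbitrarily small in $C^\infty$} (Theorem~\ref{thm:main}). These solve \eqref{eq:damped} whenever $\gamma$ vanishes on $\Omega$. Hence zero is not even locally attracting, although Corollary~\ref{cor:Leb} applies to the linearised equation (Corollary~\ref{cor:main}).

The solutions are waves rotating around a cylinder. Each angular mode of such a wave has a tail, which in the linear case never vanishes. We cancel the tail of the mode $j$ by trapping two modes of much higher frequency in neighbouring potential wells, the frequencies being chosen so that their non-linear interaction produces the mode $j$. The new modes have much smaller tails, which are cancelled further along the cylinder in the same way. The wells accumulate at a circle, beyond which the solution vanishes. Accumulating layers of this kind go back to the linear non-uniqueness examples of Pli\'s \cite{Pli61} and of Colombini, Jannelli and Spagnolo \cite{CJS87}. Non-linear interactions are used as sources in \cite{KLU18}, and the cancellation resembles a Fano resonance \cite{Fan61}. We also borrow the splitting into inner and outer problems from gluing constructions such as \cite{dPKW11}. Section~\ref{sec:line} analyses one pair of wells, Section~\ref{sec:cyl} constructs the solution on a cylinder, and Section~\ref{sec:man} transfers it to manifolds.

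We write $\TT=\RR/2\pi\ZZ$ and $\log^kN=(\log N)^k$. Convolution of sequences on $\ZZ$ is denoted by $*$, and its unit by $\delta_0$. Throughout,
$$f(u)=mu+\sum_{k\ge p}f_ku^k\quad\text{near }u=0,\qquad f_p\ne0,\qquad h=p-1,$$
where only odd $k$ occur and $p\ge3$. The letters $C,c$ denote positive constants which depend only on $f$ and may change from line to line.

\section{Trapped modes on the line}\label{sec:line}

We begin with a single well, chosen so that its resonances can be kept away from the integers. For $s>0$ let
$$S_s=-\partial_x^2+s^2\big(\tfrac14-\sech^2x\big)\quad\text{on }L^2(\RR).$$

\begin{lem}\label{lem:PT}
If $s$ is rational, then $0$ is an eigenvalue of $S_s$ only for $s=2/3$. In that case it is simple and isolated, with eigenfunction $\sech^{1/3}x$. If $s=2\ell/(3\Lambda)$ for distinct odd positive integers $\ell,\Lambda$, then $\|S_s^{-1}\|\le C\Lambda^4/(1+s)$.
\end{lem}

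\begin{proof}
Define $\nu>0$ by $\nu(\nu+1)=s^2$. The spectrum of $S_s$ consists of $[s^2/4,\infty)$ and the simple eigenvalues $s^2/4-(\nu-n)^2$ for integers $0\le n<\nu$, and the ground state is $\sech^\nu x$; see \cite[\S23, Problem~5]{LaLi}. Put $k=2n+1$. The $n$th eigenvalue has modulus at least $s|\zeta|/2$, where
$$\zeta=\nu-n-\tfrac s2=\tfrac12\big(\sqrt{4s^2+1}-s-k\big),$$
and it vanishes only if $\zeta=0$. If $\zeta=0$ then $(3s-k)^2=4k^2-3$. Since $4k^2-3$ is a square only for $k=1$, a rational $s$ must then equal $2/3$. For this value $\nu=1/3$, which proves the first claims.

For the last claim, note that
$$6\Lambda\zeta=\sqrt{16\ell^2+9\Lambda^2}-(2\ell+3\Lambda k)\ne0,$$
and that the term in brackets is an odd integer. If $\ell\ge3\Lambda^2$, the square root lies within $3/8$ of the even integer $4\ell$. Otherwise it is the square root of an integer of size at most $C\Lambda^4$. In both cases $|6\Lambda\zeta|\ge c\Lambda^{-2}$. Hence the spectrum has distance at least $c\min\{s^2,s\Lambda^{-3}\}\ge c(1+s)\Lambda^{-4}$ from $0$.
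\end{proof}

We now place two wells next to each other. Let $N$ be a large integer and let $j\le N$ be an odd positive integer. Let $L$ be the least odd integer exceeding $\exp(\log^2N)$, and put
$$D=\log^3N,\qquad L_0=L,\qquad L_1=hL+j,\qquad \rho_i=L_i/L\quad(i=0,1).$$
Both $L_0$ and $L_1$ are odd. Fix $\chi\in C_c^\infty(-\frac43,\frac43)$ with $\chi=1$ on $[-1,1]$, and a non-zero $b\in C_c^\infty(3,4)$, both with values in $[0,1]$. For $i=0,1$ let $b_i(x)=b(x-iD)$ and
$$q_i(x)=\tfrac14-\sech^2\big(\rho_i(x-iD)\big),\qquad \varphi_i(x)=\sech^{1/3}\big(\rho_i(x-iD)\big).$$
Given real parameters $\eta_0,\eta_1$ with $|\eta_i|\le e^{-D/40}$, define
$$Q(x)=\frac14+\sum_{i=0,1}\Big[\chi\Big(\frac{4(x-iD)}{D}\Big)\Big(q_i(x)-\frac14\Big)+\eta_ib_i(x)\Big].$$
For an integer $\ell$ we write
$$s=\frac{2|\ell|}{3L},\qquad H_\ell=-\partial_x^2+s^2Q.$$
We call $\ell$ \emph{high} if $s\ge N^{-6}$, and \emph{low} otherwise. Finally, let
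$$E(x)=\exp\big(-\tfrac14N^{-6}\max\{|x|-2D,0\}\big).$$
The next two lemmas hold for all large $N$, uniformly in $j$ and $\eta_0,\eta_1$. Note that $N^C\le L$ and $L^C\le e^{cD}$ for any fixed $C,c$ when $N$ is large.

\begin{lem}\label{lem:inner}
Let $\ell>0$ be odd and high, and let $F\in L^\infty(\RR)$. If $\ell\notin\{L_0,L_1\}$, then $H_\ell v=F$ has a unique bounded solution, and we put $\mu=z=0$. If $\ell=L_i$ and $z\in\RR$, then there are a unique bounded function $v$ and a unique number $\mu$ such that
$$H_\ell v=F+\mu b_i\varphi_i,\qquad v(iD)=z.$$
In both cases, for $w=1$ and for $w=E$,
\begin{equation}\label{eq:inner}
\|v/w\|_\infty+|\mu|\le L^C\big(\|F/w\|_\infty+|z|\big).
\end{equation}
\end{lem}

\begin{proof}
Since $Q=1/4$ for $|x|\ge2D$, boundedness of $v$ imposes one linear condition at each end of the line. The problem is therefore a square linear system of size two or three, and it suffices to prove \eqref{eq:inner} as an a priori estimate. Moreover, $H_\ell E\ge\frac3{16}s^2E$ for $|x|>2D$. By the maximum principle the case $w=E$ follows from the case $w=1$, which we now prove.

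If $s\le1/8$, we convolve with the Green's function $s^{-1}e^{-s|x|/2}$ of $-\partial_x^2+s^2/4$. As $\|Q-\frac14\|_1\le4$, this gives $\|v\|_\infty\le4s^{-2}\|F\|_\infty+4s\|v\|_\infty$, and \eqref{eq:inner} follows.

Let $s>1/8$, and put $X=\|v\|_\infty+|\mu|$ and $\delta(x)=\min\{|x|,|x-D|\}$. We have $Q\ge1/9$ where $\delta\ge2$. For $y\in\{2,4\}$ and $\delta(x)\ge y$ the maximum principle gives
\begin{equation}\label{eq:max}
|v(x)|\le9s^{-2}\sup_{\delta\ge y}|H_\ell v|+2e^{-s(\delta(x)-y)/3}\max_{\delta=y}|v|.
\end{equation}
Taking $y=2$, we find that $s^2|v|\le C(\|F\|_\infty+X)$ on the support of $b_i$. Taking $y=4$, we find that $(1+s^2)|v|\le C(\|F\|_\infty+e^{-cD}X)$ where $\delta\ge D/10$. By the equation the last bound also holds for $|v''|$, and hence for $|v'|$, where $\delta\ge D/8$.

Let $\chi_i(x)=\chi(8(x-iD)/D)$ and $v_i=\chi_iv$. On the support of $\chi_i$ we have $Q=q_i+\eta_ib_i$. Hence $(-\partial_x^2+s^2q_i)v_i$ equals
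$$F_i=\chi_iF-\eta_is^2b_iv-[\partial_x^2,\chi_i]v,$$
plus the term $\mu b_i\varphi_i$ if $\ell=L_i$. The preceding bounds give
$$\|F_i\|_2\le C\sqrt D\big(\|F\|_\infty+e^{-cD}X\big).$$
The operator $-\partial_x^2+s^2q_i$ is unitarily equivalent to $\rho_i^2S_{2\ell/(3L_i)}$. If $\ell\ne L_i$, Lemma~\ref{lem:PT} yields $(1+s)\|v_i\|_2\le L^C\|F_i\|_2$. Since also $\|v_i'\|_2^2\le\|F_i\|_2\|v_i\|_2+s^2\|v_i\|_2^2$, we obtain $\|v_i\|_\infty\le L^C\|F_i\|_2$. If $\ell=L_i$, pairing with $\varphi_i$ gives $|\mu|\le C\|F_i\|_2$. The component of $v_i$ orthogonal to $\varphi_i$ then has $H^1$-norm at most $C\|F_i\|_2$, and the condition $v_i(iD)=z$ controls the other component. Using \eqref{eq:max} with $y=4$ once more, we conclude that
$$X\le L^C\big(\|F\|_\infty+|z|+e^{-cD}X\big).$$
The last term can be absorbed.
\end{proof}

Let $(\phi_i,\mu_i)$ be the solution in Lemma~\ref{lem:inner} for $\ell=L_i$, $F=0$ and $z=1$, and let $s_i=2\rho_i/3$ be the corresponding value of $s$. We need to know that these two modes interact.

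\begin{lem}\label{lem:overlap}
For $i=0,1$ we have $|\mu_i-s_i^2\eta_i|\le e^{-D/30}$ and $|\phi_i(x)|\le Ce^{-\rho_i|x-iD|/3}$, $x\in\RR$. Moreover, as $N\to\infty$,
$$\int_\RR\phi_0^h\phi_1\,\dd x=(2^{p/3}+o(1))De^{-hD/3},\qquad\int_\RR|\phi_0^h\phi_1|\,\dd x\le CDe^{-hD/3}.$$
\end{lem}

\begin{proof}
With $\chi_i$ as above, $H_{L_i}(\chi_i\varphi_i)=s_i^2\eta_ib_i\varphi_i+O(e^{-D/24})$. Lemma~\ref{lem:inner} therefore gives
\begin{equation}\label{eq:approx}
\|\phi_i-\chi_i\varphi_i\|_\infty+|\mu_i-s_i^2\eta_i|\le e^{-D/30}.
\end{equation}
We recall some standard facts about Jost solutions; see \cite{DT79}. Let $\kappa>0$ and $\mathcal V\in L^1(\RR)$. The solutions of $-v''+(\kappa^2+\mathcal V)v=0$ which are bounded at $+\infty$ are the multiples of $e^{-\kappa x}\Theta(x)$, where
$$\Theta(x)=1+\frac1{2\kappa}\int_x^\infty\big(1-e^{-2\kappa(y-x)}\big)\mathcal V(y)\Theta(y)\,\dd y.$$
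Here $|\Theta|\le\exp(\|\mathcal V\|_1/2\kappa)$, and $\Theta$ depends continuously in the supremum norm on $(\kappa,\mathcal V)$. The limit $\Theta(-\infty)$ exists, and it vanishes only if $-\kappa^2$ is an eigenvalue of $-\partial_x^2+\mathcal V$.

Take $\kappa=1/3$ and $\mathcal V=s_0^2(Q-\frac14)$. Then $\phi_0(x)=\lambda e^{-x/3}\Theta(x)$ for $x\ge5$, with some constant $\lambda$. On $[\sqrt D,\infty)$ the function $\Theta$ depends only on the restriction of $\mathcal V$ to this half-line. After translation by $D$, this restriction converges in $L^1$ to $-\frac49\sech^2(hx)$. The limiting equation corresponds to $S_{2/(3h)}$, which has trivial kernel by Lemma~\ref{lem:PT}. Hence $\Theta=\Theta_*+o(1)$ uniformly on $[\sqrt D,D-\sqrt D]$, for a constant $\Theta_*\ne0$. Evaluating \eqref{eq:approx} at $x=\sqrt D$ shows that $\lambda\Theta_*=2^{1/3}+o(1)$. In particular $\lambda$ is bounded.

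The same argument applies to $\phi_0$ on $x\le-5$ and to $\phi_1$ on $x\ge D+5$, where the limiting potential is zero. It also applies to $\phi_1$ on $x\le D-5$, where the limiting operator is $S_{2h/3}$. Together with \eqref{eq:approx} this proves the pointwise bounds, and shows that
$$\phi_i(x)=(2^{1/3}+o(1))e^{-\rho_i|x-iD|/3},\qquad\sqrt D\le x\le D-\sqrt D.$$
Since $(\rho_1-h)D\to0$, we have $\phi_0^h\phi_1=(2^{p/3}+o(1))e^{-hD/3}$ on this interval. By the pointwise bounds, the integral of $|\phi_0^h\phi_1|$ over the rest of the line is $O(\sqrt De^{-hD/3})$.
\end{proof}

\section{Compactly supported waves on a cylinder}\label{sec:cyl}

In this section we join infinitely many pairs of wells. Let $K$ be a large integer and $R=1/(K+1)$. All estimates hold for sufficiently large $K$. The notation $o(1)$ refers to $K\to\infty$ and is uniform in all other parameters.

For $n\ge1$ put $N=n+K$, and let $j$ be the largest odd integer not exceeding $n$. The intervals $J_n=[\frac1{N+1},\frac1N]$ cover $(0,R]$. To $J_n$ we attach the objects of Section~\ref{sec:line} for these values of $N$ and $j$, and we usually suppress their dependence on $n$. Thus whether $\ell$ is high or low depends on $n$. Each $\ell$ is high for only finitely many $n$, and it is low whenever $|\ell|\le N$. On $J_n$ we use the variable $x=N^{10}(r-r_n)$, where $r_n$ is the midpoint of $J_n$, and we put
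$$Y=\frac{N^8}{16},\qquad I_n=\{r\in J_n:|x|\le Y\},\qquad\kappa_n=\frac{2N^{10}}{3L}.$$
Let $a_0$ equal $\kappa_n^2/4$ on the part of $J_n$ where $|x|\le4Y$, and $\kappa_1^2/4$ on $[r_1,R]$. The remaining gaps have length at least $cN^{-2}$. On each of them let $a_0$ pass from one value to the next by a rescaled copy of a fixed smooth monotone step. Given parameters $\eta_{n,0},\eta_{n,1}$ for each $n$, define
$$a=a_0+\kappa_n^2\big(Q-\tfrac14\big)\quad\text{on }J_n.$$
Then $-\partial_r^2+\ell^2a=N^{20}H_\ell$ where $|x|\le4Y$. We extend $a$ by zero to $r\le0$ and then evenly about $r=R$. On $J_n$ the $k$th derivative of $a$ is $O_k(N^{20+10k}L^{-2})$. Hence $a\in C_c^\infty(\RR)$, and $a\to0$ in $C^\infty$ as $K\to\infty$.

Next we introduce the weights. Put $Z=e^D$, $\ep=\exp(-\log^4N)$ and
$$\tau_n(\ell)=\exp\big(-\log^5\max\{|\ell|+K,\,n+K\}\big),\qquad n\ge0,\ \ell\in\ZZ.$$
Let $P(\ell)=e^{-\sqrt{|k|}}$ if $\ell=kL$ with $k\in\ZZ\setminus\{0\}$, and $P(\ell)=0$ otherwise. Define
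\begin{align*}
B(x,\ell)&=E(x)\big(\ep P(\ell)+\ep^{-h}(P*\tau_n)(\ell)\big),\\
\widehat B(x,\cdot)&=(\delta_0+E(x)P)*(\ep\delta_0+\ep^{-h}\tau_n).
\end{align*}
Thus $\widehat B=B+\ep^{-h}\tau_n$ for $\ell\ne0$. Each of $N$, $L$, $Z$, $1/\ep$, $1/\tau_n(0)$ is eventually smaller than any fixed positive power of the next. Also $\tau_0(\ell)\le2\tau_n(\ell)$ if $n\le|\ell|+1$.

\begin{lem}\label{lem:weights}
We have $\widehat B*\widehat B\le C\ep\widehat B$. If $\ell$ is low or $|x|\ge Y$, then $B(x,\ell)\le\ep\tau_n(\ell)$.
\end{lem}

\begin{proof}
For $y_1\ge y_2\ge N$ the mean value theorem gives
$$\log^5(y_1+y_2)-\log^5y_1\le5\frac{y_2}{y_1}\log^4(2y_1)\le5\log^4(2y_2)\le\tfrac14\log^5y_2.$$
Therefore
\begin{equation}\label{eq:sub}
\tau_n(\ell_1)\tau_n(\ell_2)\le\tau_n(\ell_1+\ell_2)\,\tau_n(\ell_2)^{3/4},\qquad|\ell_1|\ge|\ell_2|.
\end{equation}
Summing, we obtain $\tau_n*\tau_n\le\tau_n(0)^{1/2}\tau_n\le\ep^{p}\tau_n$. Similarly, the inequality $\sqrt{y_1+y_2}\le\sqrt{y_1}+\frac12\sqrt{y_2}$ for $y_1\ge y_2\ge0$ gives $P*P\le C(\delta_0+P)$. Since $E\le1$, the first claim follows.

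If $\ell$ is low, then $P(\ell)=0$ and $|\ell-kL|\ge L/2$ for $k\ne0$, while $\max\{|\ell|+K,N\}\le2LN^{-6}$. As $\log^5(L/2)-\log^5(2LN^{-6})\ge\log^5N$, we get $(P*\tau_n)(\ell)\le C\tau_n(0)\tau_n(\ell)$, which suffices. For arbitrary $\ell$, \eqref{eq:sub} gives
$$\tau_n(\ell-kL)\le\frac{\tau_n(\ell)}{\tau_n(kL)}\le\exp\big(C\log^5(2|k|)+C\log^{10}N\big)\tau_n(\ell),\qquad k\ne0.$$
Together with $P\le(P*\tau_n)/\tau_n(0)$ this shows that $B\le E\exp(C\log^{10}N)\tau_n$. It remains to note that $E(x)\le e^{-N}$ for $|x|\ge Y$.
\end{proof}

The next lemma isolates the obstruction to compact support, which is one number for each mode. Let $e_\ell$ be the indicator function of $J_\ell$ divided by the length of $J_\ell$.

\begin{lem}\label{lem:outer}
For each $\ell\ge1$ there is $\psi_\ell\in C[0,R]$, with $0<\psi_\ell\le C$ and $\psi_\ell=1+o(1)$ on $J_\ell\cup J_{\ell+1}$, such that the following holds. If $G\in L^1(0,R)$ and $\lambda=\int_0^RG\psi_\ell\,\dd r$, then the problem
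$$-V''+\ell^2a_0V=G-\lambda e_\ell,\qquad V(0)=V'(0)=V'(R)=0,$$
has a unique solution. It satisfies $\|V\|_\infty\le CR\|G\|_1$, and $|V(r)|\le CR\int_0^r|G|$ for $r\in J_n$ with $n>\ell$.
\end{lem}

\begin{proof}
Let $\psi_\ell''=\ell^2a_0\psi_\ell$, $\psi_\ell'(R)=0$ and $\int e_\ell\psi_\ell=1$. Then $\psi_\ell$ is positive and non-increasing, and $y=-\psi_\ell'/\psi_\ell$ solves $y'=y^2-\ell^2a_0$ with $y(R)=0$. Put $r_*=2/(\ell+K)$. For $r\le\min\{r_*,R\}$ we have $\ell^2a_0\le1$, so comparison from the right gives $y\le1+(r_*-r)^{-1}$. Thus $0\le y\le1+\ell+K$ on $[0,1/(\ell+K)]$, which proves the claims about $\psi_\ell$.

Let $V$ be the solution with $V(0)=V'(0)=0$. Green's identity and the choice of $\lambda$ give $V'(R)=0$. Since $a_0\ge0$, the Green's function for the conditions $V(0)=V'(R)=0$ takes values in $[0,R]$. This gives the first bound. To the left of $J_\ell$ we have $e_\ell=0$ and $\ell^2a_0\le1$, so the second bound follows from Gronwall's inequality.
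\end{proof}

We can now prove the result on which the paper rests.

\begin{thm}\label{thm:cyl}
Let $f\colon\RR\to\RR$ be odd, real-analytic and not linear, and let $k_0\ge1$ and $\delta>0$. Then there exist real-valued functions $\alpha\in C_c^\infty(-\delta,\delta)$ and $u\in C_c^\infty((-\delta,\delta)\times\TT)$, both of $C^{k_0}$-norm less than $\delta$, such that $\partial_\theta u\not\equiv0$ and
\begin{equation}\label{eq:cyl}
-\partial_\xi^2u-\alpha(\xi)\partial_\theta^2u+(1-\alpha(\xi))f(u)=0.
\end{equation}
\end{thm}

\begin{proof}
\emph{Step 1: removal of the linear term.} Given $a$ as above, let $\omega$ solve
$$(\omega^{-2}\omega')'=m(\omega^3-a/\omega),\qquad\omega(R)=1,\quad\omega'(R)=0.$$
This function exists on an interval about $R$ of fixed length. It is even about $R$, its derivatives are bounded independently of $K$, and $\omega=1+o(1)$ on $[0,2R]$. Put $\xi=\int_R^r\omega^2$, $\alpha=a\omega^{-4}$ and $u=\omega U$. Then $\omega^3\partial_\xi^2u=\partial_r^2U+\omega(\omega^{-2}\omega')'U$, so for small $U$ equation \eqref{eq:cyl} becomes
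\begin{equation}\label{eq:red}
-\partial_r^2U-a\,\partial_\theta^2U=F,\qquad F=-\sum_{k\ge p}c_k(r)U^k,
\end{equation}
where $c_k=f_k(\omega^4-a)\omega^{k-1}$. On $[0,R]$ we have $|c_k|\le C^k$ and $c_p=f_p+o(1)$, and each $c_k$ depends continuously on $a$ in the supremum norm. We seek $U=\sum_{\ell\text{ odd}}U_\ell(r)e^{i\ell\theta}$ with $U_{-\ell}=U_\ell$ real. Then $F$ has the same form, with coefficients $F_\ell$. From now on $\ell$ is odd and positive unless stated otherwise.

\emph{Step 2: the unknowns.} Let $\mathcal C$ be the set of all families $(\eta,\beta,V,W)$ of real numbers and real functions with the following properties.
\begin{enumerate}[(i)]
\item $|\eta_{n,i}|\le e^{-D/40}$ for $n\ge1$ and $i=0,1$.
\item $\beta_n=1$ for odd $n$, and $\beta_n\in[-2,-\frac12]$ for even $n$.
\item $V_\ell\in C[0,R]$ and $|V_\ell|\le\tau_n(\ell)$ on $J_n$. If $\ell$ is high for $n$, then $V_\ell''=\ell^2a_0V_\ell$ on $I_n$.
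\item If $\ell$ is high for $n$, then $W_{n,\ell}\in C_b(\RR)$ and
$$|W_{n,\ell}(x)|\le\ep B(x,\ell)+\ep^{1/2}\tau_n(\ell).$$
On each of the half-lines $\pm x\ge Y$ it is a multiple of $e^{-s|x|/2}$.
\end{enumerate}
This is a non-empty closed convex subset of a countable product of Banach spaces. Given a point of $\mathcal C$, define for each $n$ the amplitudes
$$z_0=\ep,\qquad z_1=\beta_n\tau_0(j)\,\frac{N^{10}e^{hD/3}}{2^{p/3}pf_pD\,\ep^h}.$$
Thus $1\le|z_1|\ep^h/\tau_0(j)\le Z^C$. The role of (ii) is to keep $z_1$ away from zero while allowing $\beta_j+\beta_{j+1}$ to take either sign. Put $\Phi_{n,\ell}=W_{n,\ell}+z_i\phi_i$ if $\ell=L_i$, and $\Phi_{n,\ell}=W_{n,\ell}$ for all other high $\ell$. With $\chi_Y(x)=\chi(x/2Y)$, define on $J_n$
$$U_\ell=V_\ell+\chi_Y\Phi_{n,\ell}\quad(\ell\text{ high}),\qquad U_\ell=V_\ell\quad(\ell\text{ low}).$$

\emph{Step 3: the non-linear term.} Work on $J_n$, and let
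$$U^0=2\chi_Y\big(z_0\phi_0\cos L_0\theta+z_1\phi_1\cos L_1\theta\big).$$
We have $|\phi_i|\le L^CE$ and $(P*\tau_n)(L_1)\ge c\tau_0(j)$. Hence
\begin{equation}\label{eq:size}
|z_i\phi_i|\le Z^CB(x,L_i),\qquad|(U-U^0)_\ell|\le2\tau_n(\ell)+\ep B\le2\ep\widehat B.
\end{equation}
By Lemma~\ref{lem:weights} it follows that
$$|(U^k)_\ell|\le Z^{Ck}\ep^{k-1}\widehat B,\qquad\big|\big(U^p-(U^0)^p\big)_\ell\big|\le Z^C\ep^p\widehat B.$$
So the series defining $F$ converges, and the coefficients of $F+c_p(U^0)^p$ are bounded by $Z^C\ep^p\widehat B=Z^C(\ep^pB+\ep\tau_n)$.

The frequencies of $(U^0)^p$ are sums of $p$ terms $\pm L$ or $\pm(hL+j)$. They have the form $kL+k'j$ with $|k|\le ph$ and $|k'|\le p$. Suppose that $k=0$. Since $h$ is even and $p$ is odd, an odd number $\nu$ of the terms are of the second kind. These contribute at least $h$ in modulus to $k$, and the others at most $p-\nu$. Hence $\nu=1$, the frequency is $\pm j$, and its coefficient is $p\chi_Y^p\ep^hz_1\phi_0^h\phi_1$. If $\ell=kL+k'j$ with $k\ne0$, then $\tau_n(\ell)\le\tau_n(k'j)\le C(P*\tau_n)(\ell)$, so that
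$$|((U^0)^p)_\ell|\le Z^C\ep^hE(x)\widehat B(0,\ell)\le Z^C\ep^hB(x,\ell).$$
On $J_n$ put $F^0_j=-pc_p\chi_Y^p\ep^hz_1\phi_0^h\phi_1$, and $F^0_\ell=0$ for $\ell\ne j$. We have shown that
\begin{equation}\label{eq:F}
|F_\ell-F_\ell^0|\le Z^C\big(\ep^2B(x,\ell)+\ep\tau_n(\ell)\big)\quad\text{on }J_n.
\end{equation}
The function $F_\ell^0$ is supported in $J_\ell\cup J_{\ell+1}$. By Lemmas~\ref{lem:overlap} and~\ref{lem:outer} and the choice of $z_1$,
\begin{equation}\label{eq:F0}
\|F_\ell^0\|_1\le C\tau_0(\ell),\qquad\int_0^RF_\ell^0\psi_\ell\,\dd r=-\big(1+\beta_{\ell+1}+o(1)\big)\tau_0(\ell).
\end{equation}

\emph{Step 4: the inner equations.} We define a new family $(\tilde\eta,\tilde\beta,\tilde V,\tilde W)$ and check that it lies in $\mathcal C$. If $\ell$ is high for $n$, let $\tilde W_{n,\ell}$ be the solution from Lemma~\ref{lem:inner} with $z=0$ and right-hand side
\begin{equation}\label{eq:rhs}
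N^{-20}F_\ell\mathbf 1_{I_n}-s^2\big(Q-\tfrac14\big)V_\ell.
\end{equation}
For $\ell=L_i$ denote the corresponding multiplier $\mu$ by $\nu_i$. By (iii), $\partial_x^2V_\ell=s^2V_\ell/4$ on $I_n$. Hence $|V_\ell|\le2e^{-sY/4}\tau_n(\ell)$ for $|x|\le2D$, and since $sY\ge N^2/16$ the second term in \eqref{eq:rhs} is at most $\ep\tau_n(\ell)$ in modulus. As $F_\ell^0=0$ on $J_n$, we can use \eqref{eq:F} to split \eqref{eq:rhs} into two parts, and apply \eqref{eq:inner} with $w=E$ to one and $w=1$ to the other. This gives
$$|\tilde W_{n,\ell}|\le Z^C\big(\ep^2B+\ep\tau_n(\ell)\big),\qquad|\nu_i|\le Z^C\big(\ep^2B(0,L_i)+\ep\tau_n(L_i)\big).$$
Since \eqref{eq:rhs} is supported in $I_n$, the function $\tilde W_{n,\ell}$ satisfies (iv). Next, $B(0,L_0)\le2\ep$ and $B(0,L_1)\le C\ep^{-h}\tau_n(0)\le C|z_1|$. Therefore $|\nu_i|\le Z^C\ep^2|z_i|$. We put
$$\tilde\eta_{n,i}=\eta_{n,i}-s_i^{-2}(\mu_i+\nu_i/z_i).$$
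Lemma~\ref{lem:overlap} gives $|\tilde\eta_{n,i}|\le Ce^{-D/30}+Z^C\ep^2$, so (i) holds.

\emph{Step 5: the outer equations.} Define $G_\ell$ on $J_n$ by
$$G_\ell=\begin{cases}F_\ell\mathbf 1_{J_n\setminus I_n}+[\partial_r^2,\chi_Y]\Phi_{n,\ell}&\text{if $\ell$ is high},\\ F_\ell-\ell^2(a-a_0)V_\ell&\text{if $\ell$ is low}.\end{cases}$$
We claim that
\begin{equation}\label{eq:G}
\|G_\ell-F_\ell^0\|_{L^1(J_n)}\le CN^{-2}\tau_n(\ell).
\end{equation}
The length of $J_n$ is at most $N^{-2}$. Wherever $F_\ell$ enters the definition of $G_\ell$, we have $|F_\ell-F_\ell^0|\le\tau_n(\ell)$ by \eqref{eq:F} and Lemma~\ref{lem:weights}. For high $\ell$, the same lemma, (iv) and \eqref{eq:size} give $|\Phi_{n,\ell}(\pm Y)|\le2\ep^{1/2}\tau_n(\ell)$. Beyond these points $\Phi_{n,\ell}$ is a multiple of $e^{-s|x|/2}$. The commutator is therefore bounded by
$$CN^{20}(1+s)e^{-sY/2}\ep^{1/2}\tau_n(\ell)\le\tau_n(\ell).$$
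For low $\ell$ we have $\int_{J_n}\ell^2|a-a_0|\,\dd r\le4N^{10}s^2\le4N^{-2}$. This proves \eqref{eq:G}.

Let $\tilde V_\ell$ and $\lambda_\ell$ be given by Lemma~\ref{lem:outer} with $G=G_\ell$. Put $\tilde\beta_\ell=1$ and
$$\tilde\beta_{\ell+1}=\beta_{\ell+1}+\lambda_\ell/\tau_0(\ell).$$
Summing \eqref{eq:G} over $n$ gives $\|G_\ell-F_\ell^0\|_1\le C\tau_0(\ell)/K$. By \eqref{eq:F0} we obtain $\tilde\beta_{\ell+1}=-1+o(1)$, so (ii) holds. We also obtain $\|\tilde V_\ell\|_\infty\le CR\tau_0(\ell)$, which is at most $\tau_n(\ell)$ for $n\le\ell+1$. If $n\ge\ell+2$, then $F_\ell^0$ vanishes on $J_n$ and to the left of it. The second bound in Lemma~\ref{lem:outer}, together with \eqref{eq:G} and the fact that $\tau_n$ is non-increasing in $n$, then gives $|\tilde V_\ell|\le CR\tau_n(\ell)\le\tau_n(\ell)$ on $J_n$. Finally, if $\ell$ is high for $n$, then $G_\ell$ and $e_\ell$ vanish on $I_n$. Thus (iii) holds.

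\emph{Step 6: the fixed point.} The map $\mathcal C\to\mathcal C$ just defined is continuous in the product topology. Indeed, $a$ and the $c_k$ depend continuously on $\eta$, and for fixed $n,\ell$ the solutions in Lemma~\ref{lem:inner} depend continuously on $\eta$ and on the data, by \eqref{eq:inner} applied to differences. The series defining $F_\ell$ on $J_n$ is dominated as in Step~3, and the sum over $n$ defining $G_\ell\in L^1$ is dominated by \eqref{eq:G}. For fixed indices, the functions $\tilde V_\ell$ and $\tilde W_{n,\ell}$ and their first derivatives are bounded uniformly over $\mathcal C$, and $\tilde W_{n,\ell}$ is determined by its restriction to $[-Y,Y]$. Hence the image of the map is relatively compact. By the Schauder--Tychonoff theorem there is a fixed point.

At the fixed point $\lambda_\ell=0$ for all $\ell$, and $z_i\mu_i+\nu_i=0$ for all $n$ and $i$. Thus $-V_\ell''+\ell^2a_0V_\ell=G_\ell$, and $H_\ell\Phi_{n,\ell}$ equals \eqref{eq:rhs} for every high $\ell$. The latter means that
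$$(-\partial_r^2+\ell^2a)(\chi_Y\Phi_{n,\ell})=F_\ell\mathbf 1_{I_n}-\ell^2(a-a_0)V_\ell-[\partial_r^2,\chi_Y]\Phi_{n,\ell}.$$
Adding the two equations, and noting that $U_\ell=V_\ell$ near both ends of $[0,R]$, we find that
$$-U_\ell''+\ell^2aU_\ell=F_\ell,\qquad U_\ell(0)=U_\ell'(0)=U_\ell'(R)=0.$$
We extend $U$ by zero to $r\le0$ and evenly about $r=R$. The extension solves \eqref{eq:red} and is supported in $[0,2R]\times\TT$. By \eqref{eq:size}, for every $k\ge0$ we have
$$\sum_\ell|\ell|^k|U_\ell|\le Z^C\sum_\ell|\ell|^k\widehat B(0,\ell)\le C_kZ^CL^k\ep\quad\text{on }J_n,$$
and the right-hand side tends to zero as $N\to\infty$. So all $\theta$-derivatives of $U$ are continuous, and they tend to zero uniformly as $K\to\infty$. By \eqref{eq:red},
$$U(r,\theta)=-\int_0^r(r-r')\big(a\,\partial_\theta^2U+F\big)(r',\theta)\,\dd r'.$$
Here $F$ is a smooth function of $(r,U)$ which vanishes for $U=0$, and its derivatives are bounded independently of $K$. Induction on the number of $r$-derivatives now shows that $U$ is smooth and that $U\to0$ in $C^\infty$ as $K\to\infty$. Finally, $U_L(r_n)=\ep+V_L(r_n)\ne0$, so $\partial_\theta U\not\equiv0$. The theorem follows from Step~1 on taking $K$ large.
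\end{proof}

\begin{rem}
The assumption that $f$ is not linear is necessary. For linear $f$, each Fourier coefficient of a solution of \eqref{eq:cyl} satisfies a linear ordinary differential equation, and so vanishes if it has compact support.
\end{rem}

\section{Compactly supported waves on manifolds}\label{sec:man}

We now read \eqref{eq:cyl} as the equation for a rotating wave. The construction is local, so the manifold need not be compact.

\begin{thm}\label{thm:main}
Let $(\MM,g_0)$ be a smooth Riemannian manifold of dimension $d\ge2$, and let $\Omega$ be a non-empty open subset of its interior. Let $f\colon\RR\to\RR$ be odd, real-analytic and not linear. Then there exist a compact set $\Gamma\subset\Omega$, a smooth metric $g$ equal to $g_0$ outside $\Gamma$, and real-valued solutions $u_k\in C^\infty(\RR\times\MM)$, $k\ge1$, of
\begin{equation}\label{eq:undamped}
\partial_t^2u-\Delta_gu+f(u)=0
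\end{equation}
with the following properties. Each $u_k$ is $2\pi$-periodic in $t$, is not stationary, and is supported in $\RR\times\Gamma$, and $u_k\to0$ in $C^\infty$ as $k\to\infty$.

If $\MM=\TT^d$ with its flat metric and $\Omega$ is a neighbourhood of $\{0\}\times\TT^{d-1}$, then $g$ may be chosen arbitrarily close to the flat metric in $C^\infty$.
\end{thm}

\begin{proof}
Let $0<\delta<1$. By Theorem~\ref{thm:cyl} and translation in $\xi$, for each $k\ge1$ there is a solution $(\alpha_k,v_k)$ of \eqref{eq:cyl} with $\partial_\theta v_k\not\equiv0$, such that both functions are supported in $2^{-k-1}\delta<\xi<2^{-k}\delta$ and have $C^k$-norm less than $2^{-k}\delta$. Then $\alpha=\sum_k\alpha_k$ is smooth, $|\alpha|<1$, and each $v_k$ solves \eqref{eq:cyl} with this one coefficient $\alpha$.

The torus $\TT^{d-1}$ embeds as a hypersurface in $\RR^d$. Hence $\Omega$ contains an open set diffeomorphic to $(-3,3)\times\TT\times\TT^{d-2}$, with coordinates $(\xi,\theta,y)$. Let $\Gamma=\{|\xi|\le2\}$. Using a cut-off function, choose a metric $g$ which equals $g_0$ outside $\Gamma$ and is given for $|\xi|\le1$ by
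$$g=(1-\alpha(\xi))(\dd\xi^2+\dd\theta^2)+|\dd y|^2.$$
In this region $\Delta_g$ acts on functions independent of $y$ as $(1-\alpha)^{-1}(\partial_\xi^2+\partial_\theta^2)$. Put $u_k(t,\xi,\theta,y)=v_k(\xi,\theta-t)$, extended by zero. Then
$$(1-\alpha)\big(\partial_t^2u_k-\Delta_gu_k+f(u_k)\big)=-\partial_\xi^2v_k-\alpha\,\partial_\theta^2v_k+(1-\alpha)f(v_k)=0,$$
as required. On the flat torus we use the standard coordinates and the displayed formula for $g$ everywhere, with $\delta$ small. Since we may also ask that the first $k_0$ derivatives of every $\alpha_k$ be as small as we like, for any given $k_0$, the last claim follows.
\end{proof}

This settles the questions raised in Section~\ref{sec:intro-dummy}\!\!1.

\begin{cor}\label{cor:main}
In Theorem~\ref{thm:main} let $\MM$ be compact and connected, and let $f'(0)\ge0$, with $f'(0)>0$ if $\MM$ has no boundary. For instance, let $f(u)=u+u^3$. Let $\gamma\ge0$ be any smooth function which vanishes on $\Omega$ but not identically. Then the following hold for the metric $g$.
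\begin{enumerate}[(a)]
\item The semigroup of the linearisation of \eqref{eq:damped} at zero satisfies $\|T(t)A^{-1}\|=O(1/\log t)$ as $t\to\infty$.
\item Every $C^\infty$-neighbourhood of zero contains initial data for which \eqref{eq:damped} has a smooth solution that is periodic and not stationary. This solution vanishes on $\RR\times\{\gamma>0\}$, has constant energy, and does not tend to zero, even weakly.
\end{enumerate}
\end{cor}

\begin{proof}
Part (a) is Corollary~\ref{cor:Leb}. For part (b), note that $\gamma\partial_tu_k=0$ and that $u_k$ vanishes near the boundary, so $u_k$ solves \eqref{eq:damped}.
\end{proof}

\begin{rem}
\begin{enumerate}[(a)]
\item This phenomenon requires the function $M$ in Theorem~\ref{thm:BD} to grow faster than any polynomial, as the following standard argument shows. Let $\MM$ have no boundary, let $M$ be a polynomial, and write $\|\cdot\|_k$ for the norm of $D(A^k)=H^{k+1}\times H^k$. By Theorem~\ref{thm:BD} there is $k>d$ such that $\|T(t)w\|_d\le C'(1+t)^{-2}\|w\|_k$. For a small smooth solution $w=(u,\partial_tu)$ put
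$$X(t)=\sup_{t'\le t}\big(\|w(t')\|_k+(1+t')^2\|w(t')\|_d\big).$$
Duhamel's formula and the estimate $\|f(u)-mu\|_{H^k}\le C'\|u\|_\infty^2\|u\|_{H^k}$ give $X\le C''(\|w(0)\|_k+X^3)$. So small smooth solutions decay.
\item Taking $\MM=\RR^d$ in Theorem~\ref{thm:main} gives a compactly supported perturbation of the Euclidean metric for which the defocusing cubic and quintic wave equations have arbitrarily small solutions that remain in a fixed ball for all time. Thus local energy decay and scattering for small data also fail on such backgrounds.
\item The metric $g$ is smooth but not analytic, and it depends on $f$. The argument does not decide whether \eqref{eq:damped} is stabilised by every damping when the metric is analytic, for instance on a Euclidean domain.
\end{enumerate}
\end{rem}

\end{document}
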